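\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{Teo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypo}[thm]{Hypothesis}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\e}{\varepsilon}\newcommand{\ii}{{\rm i}}\newcommand{\pa}{\partial}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\bo}{\bar\omega}\newcommand{\wo}{\widetilde\omega}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
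\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\sF}{\mathsf F}\newcommand{\sS}{\mathsf S}\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\res}{res}

\begin{document}

\title[Quasi-periodic gravity waves on arbitrary tori]{Quasi-Periodic Traveling
Gravity Water Waves on Arbitrary Flat Tori and at Fixed Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feola, Montalto and Terracina constructed small time quasi-periodic traveling
gravity waves in three dimensions. Their torus is generic, and the depth belongs
to a Cantor set that changes with the amplitudes. We remove the assumption on the
torus and we fix the depth. On every flat torus, at every finite depth outside a
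countable set, most small superpositions of finitely many plane waves of distinct
wavelengths are close to exact quasi-periodic traveling waves of Gevrey class. On
the standard square torus all algebraic depths are allowed. For suitable wave
vectors the construction works on every torus at every depth, including infinite
depth. We also show that neither the exceptional depths nor the condition on the
wavelengths can be dropped.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In linear theory a sea state is a sum of plane waves, each moving at its own
speed. A basic question is whether such a sum is the leading term of a solution
of the full free boundary problem for all times. For one wave the answer is the
classical Stokes wave. For two oblique waves it was given by Craig and Nicholls
\cite{CN} with surface tension, and by Iooss and Plotnikov \cite{IP1,IP2} without.
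These solutions are steady in a moving frame. With more waves than horizontal
dimensions there is no such frame, and one faces a KAM problem for a quasi-linear
equation in several space variables.

Feola, Montalto and Terracina \cite{FMT} solved this problem for pure gravity
waves under two restrictions. The scalar products of a basis of the dual lattice
must be rationally independent, which rules out all square, rectangular and
hexagonal tori. Moreover the depth is finite and serves as a parameter, so that no
prescribed depth is covered. This paper removes both restrictions. Informally, the
result is as follows.

\begin{Teo}{\bf (Quasi-periodic 3D gravity waves on any torus).}
On every flat torus there is a countable set of exceptional depths with the
following property. At any other finite depth, and for any finite set of wave
vectors of distinct lengths, most small linear waves continue to quasi-periodic
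traveling gravity waves. For suitably chosen wave vectors such waves exist at
every depth $h\in(0,\infty]$, with any number of frequencies.
\end{Teo}

The proof in \cite{FMT} diagonalizes the linearized equation, and the second
Melnikov conditions needed for this are not available here. On a symmetric lattice
some of the divisors vanish for all depths. At a fixed depth there is, in addition,
an infinite family of divisors that the amplitudes may fail to move. We keep all
these resonances in the normal form, and show that they group the Fourier modes
into blocks of bounded cardinality.

\subsection{Formulation of the problem and main results}

Let $\Gamma\subset\R^d$ be a lattice, $d\ge2$, let $\T^d_\Gamma=\R^d/\Gamma$, and
let $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. The physical case is $d=2$. The
fluid fills $-h<z<\eta(t,x)$, with $h\in(0,\infty]$, and gravity equals $1$. If
$\psi$ is the trace of the velocity potential and $G(\eta)$ is the
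Dirichlet--Neumann operator, the equations are \cite{Z,CS}
\begin{equation}\label{ww}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac12|\nabla\psi|^2
+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
As usual $\eta$ has zero mean and $\psi$ is taken modulo constants.

\medskip\noindent{\bf Linear waves.}
The dispersion law is $\Omega(\xi)=\sqrt{|\xi|\tanh(h|\xi|)}$, and
$G(0)=\Omega^2$. We consider tangential sites
\begin{equation}\label{sites}
S=(k_1,\dots,k_\nu)\in(\Gamma^*)^\nu,\qquad 0<|k_1|<\dots<|k_\nu| .
\end{equation}
Put $Kx=(k_i\cdot x)_i$, $k(\ell)=\sum_i\ell_ik_i$ and $\bo_i=\Omega(k_i)$. The
linearization of \eqref{ww} at rest is solved by $u_a(Kx-\bo t)$, where
\[
u_a(\theta)=\sum_{i=1}^\nu a_i\,(\cos\theta_i,\ \bo_i^{-1}\sin\theta_i),
\qquad\theta\in\T^\nu,\quad a\in(0,\infty)^\nu .
\]

\noindent{\bf Traveling quasi-periodic solutions.}
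We fix once and for all an arbitrary integer $\mathfrak s\ge d+10$.

\begin{defn}{\bf (Persistence and stability).}\label{def}
The amplitude $a$ \emph{persists} at depth $h$ if \eqref{ww} has a solution
$u(Kx-\wo t)$, with $\wo\in\R^\nu$ Diophantine and $u:\T^\nu\to\R^2$ of Gevrey
class $4$, such that
\[
\|u-u_a\|_{C^{\mathfrak s}}+|\wo-\bo|\le|a|^{4/3}.
\]
The wave is \emph{linearly stable} if the following holds for
$0\le s\le\mathfrak s$. For each solution $(\hat\eta,\hat\psi)$ of the linearized
system with $\int\hat\eta=0$, the distance from the span of the functions
$\pa_{\theta_i}u(Kx-\wo t)$ is bounded, for all $t$, by a constant times the
initial norm. The norm is
$\|\hat\eta\|_{H^s}+\|\hat\psi-B\hat\eta\|_{\dot H^{s+1/2}}$, where $B$ is the
vertical velocity at the surface.
\end{defn}

The lower density of a set $\cA$ of amplitudes is
$\liminf_{\e\to0}\e^{-\nu}|\cA\cap(0,\e)^\nu|$, where $|\cdot|$ is inner Lebesgue
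measure. Let $\F\subset\R$ be the field generated by the scalar products of
vectors of $\Gamma^*$. The explicit $\nu\times\nu$ matrices $A$ and
$\widetilde A$ of nonlinear frequency shifts are defined in \eqref{twist}.

\begin{thm}{\bf (Quasi-periodic traveling waves on arbitrary tori).}\label{main}
For every lattice $\Gamma$ there is a countable set $\cE\subset(0,\infty)$ such
that the following holds for all $\nu$ and all $S$ as in \eqref{sites}.
\begin{itemize}
\item[(i)] {\bf Fixed depth.} At every $h\in(0,\infty)\setminus\cE$ the
persistent amplitudes have density one. If $\F$ consists of algebraic numbers,
then $\cE$ contains no algebraic number.
\item[(ii)] {\bf Fixed amplitudes.} For $0<h_1<h_2<\infty$, the measure of the set
of depths in $[h_1,h_2]$ at which $a$ persists tends to $h_2-h_1$ as $a\to0$.
\item[(iii)] {\bf Stability.} Suppose that for all $i,j$ and all
$\xi,\xi'\in\Gamma^*$
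\begin{equation}\label{kite}
|\xi|=|k_i|,\quad|\xi'|=|k_j|,\quad\xi+\xi'=k_i+k_j
\qquad\Longrightarrow\qquad\xi=k_i .
\end{equation}
Then {\rm(ii)} holds with linearly stable waves, and so does {\rm(i)} for almost
every $h$.
\item[(iv)] {\bf Infinite depth.} Suppose that $\sqrt{|k_i|/|k_j|}\notin\F$ for
$i\ne j$, and that $A,\widetilde A$ are invertible at $h=\infty$. Then the
persistent amplitudes at $h=\infty$ have density one. Every nonempty open cone of
$(\R^d)^\nu$ that meets the region $0<|k_1|<\dots<|k_\nu|$ contains such an $S$.
\item[(v)] {\bf Every depth.} Let $S$ be as in {\rm(iv)}, and let $h\in(0,\infty)$
and $\delta>0$ be arbitrary. For all large integers $n$, the persistent amplitudes
for the sites $nS$ at depth $h$ have lower density at least $1-\delta$.
\end{itemize}
\end{thm}

One might hope that (i) holds at every depth and for every finite set of wave
vectors. Both extensions are false.

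\begin{thm}{\bf (Obstructions).}\label{sharp}
In each of the following cases, for every compact set
$\mathcal K\subset(0,\infty)^\nu$ and all small $\e$, no amplitude in
$\e\mathcal K$ persists.
\begin{itemize}
\item[(a)] $\Gamma^*=\Z^2$, $S=((1,0),(-1,0),(0,1))$, and $h\in(0,\infty]$ is
arbitrary.
\item[(b)] $\Gamma$ is arbitrary, $h$ belongs to a certain infinite set of finite
depths, and $S$ is a suitable pair satisfying \eqref{sites}. In particular $\cE$
is necessarily infinite on every torus.
\end{itemize}
\end{thm}

We comment on these statements.

\smallskip
$\bullet$ Under the lattice hypothesis of \cite{FMT}, vectors of $\Gamma^*$ of
equal length agree up to sign, and this implies \eqref{kite}. Hence (ii) and (iii)
contain the main theorem of \cite{FMT}. The waves there have a finite Sobolev
regularity that determines the smallness threshold. Those found here are
$C^\infty$. No result of \cite{FMT} is used in our proofs.

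\smallskip
$\bullet$ Item (i) involves no external parameter. For instance, on
$\R^2/(2\pi\Z)^2$ at depth $1$ it applies to every set \eqref{sites}.

\smallskip
$\bullet$ Existence does not require \eqref{kite}, which fails on $\Z^2$ for
$k_1=(1,1)$, $k_2=(2,-1)$. We do not prove stability without \eqref{kite}, nor at
a prescribed depth. We also do not determine the smallest possible $\cE$, or which
sets with repeated lengths admit waves.

\medskip\noindent{\bf Related results.} We refer to \cite{Be} for a survey.

\noindent\emph{2D water waves.} Time periodic standing gravity waves on deep water
were found in \cite{IPT}. Quasi-periodic standing waves were constructed in
\cite{BM,BBHM} and traveling ones in \cite{BFM1,BFM2}, in each case by varying a
physical parameter. Feola and Giuliani \cite{FG} treated traveling waves in
infinite depth with the amplitudes as the only parameters. Item (iv) is a
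three-dimensional counterpart of their existence theorem.

\noindent\emph{3D water waves.} Besides the works quoted above, recent results
with surface tension concern steady waves on arbitrary lattices \cite{BBM} and the
lifespan of small periodic solutions \cite{FMM}. The third order theory of
interacting waves goes back to \cite{Ph,LP}; see \cite{MF} for finite depth.

\noindent\emph{Other models.} In higher dimension, quasi-periodic solutions with
at most $d$ frequencies were obtained in \cite{YY} for quasi-linear
Schr\"odinger equations. Traveling waves for a quasi-geostrophic equation were
obtained in \cite{GZ} by varying the deformation radius.

\medskip\noindent{\bf Notations.}
We write $|\ell|=\sum|\ell_i|$ on $\Z^\nu$, and $\jap{v}=1+|v|$ for vectors. For a
function $f$ on $\T^\nu$, the Fourier coefficients are $f_\ell$ and the mean is
$\jap f$. We write $a^2=(a_i^2)_i$ and $E=\diag(1,-1)$.

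\subsection{Scheme of the proof}

\noindent$(i)$ {\bf Lagrangian formulation.} We parametrize the surface by fluid
particles. The linearized system then has no transport term, and no change of
variables on the torus is needed to invert it.

\smallskip\noindent$(ii)$ {\bf Regularization.} The linearized operator is
conjugated to a Fourier multiplier plus a smoothing remainder. This step follows
the strategy of \cite{BBHM} in the form given in \cite{FMT}: the time derivative
dominates the sublinear dispersion, and conservation of momentum makes time
averages independent of $x$. At fixed depth the divisors are as small as powers
of the amplitude. We compensate with weights which record that the $\ell$-th
harmonic has size $|a|^{|\ell|}$.

\smallskip\noindent$(iii)$ {\bf Block reduction.} The remainder is reduced to a
block diagonal operator, in general not normal, whose blocks depend on the
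parameters and have bounded cardinality. Block normal forms are familiar from
\cite{EK,PP}, and the idea of dispensing with second Melnikov conditions goes back
to \cite{Bo1}.

\smallskip\noindent$(iv)$ {\bf Nonlinear iteration.} Steps $(ii)$ and $(iii)$ are
carried out with finitely many derivatives and without tame estimates. They give
an inverse that is concentrated near the diagonal. Truncation and a Neumann series
turn it into an approximate inverse on Gevrey spaces, in the spirit of
\cite{CW,Bo2}. As in \cite{BB}, the good parameters are described through the
limit of the iteration, so the spectral analysis is performed only once.

\section{Functional setting}\label{sec:fun}

\subsection{Parameters and spaces of functions}

Fix $S$ and a reference depth $h_0\in(0,\infty]$. Let $I$ be a compact interval
that is a neighborhood of $h_0$ in $(0,\infty]$. It will be shrunk finitely many
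times. We write $a=\e\alpha$, and $\e$ is always chosen last. We treat two
parameter sets $\cP$ simultaneously.
\begin{itemize}
\item[(A)] $\lambda=\alpha\in\cP=[0,1]^\nu$. The depth $h\in I$ is frozen, and all
bounds are uniform in $h$.
\item[(H)] $h_0<\infty$ and $\lambda=(\alpha,h)\in\cP=[0,1]^\nu\times I$. Measures
are taken in $h$, for each fixed $\alpha$.
\end{itemize}
The norm of $C^q(\cP)$ is denoted by $|\cdot|_*$. The integer $q$ is fixed in
Section \ref{sec:blocks} and depends only on $S$ and $h_0$. Put
\[
[\ell]=\e^{-1}+|\ell|,\qquad \mathtt g(\ell)=[\ell]^{1/4}-\e^{-1/4},\qquad
\|u\|_{\varrho,s}=\sum_\ell e^{\varrho\mathtt g(\ell)}\jap\ell^s|u_\ell|,
\qquad0\le\varrho\le2 .
\]
Constants are regarded as functions supported at $\ell=0$. Since $\mathtt g$ is
subadditive, these are algebra norms. With
$\dd(\ell,\ell')=\min_\pm|\ell\pm\ell'|$ we have
\begin{equation}\label{gev}
\mathtt g(\ell)-\mathtt g(\ell')\le\dd(\ell,\ell')[\ell']^{-3/4},\qquad
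\|u\|_{\varrho-\delta,s}\le C_s(\e\delta)^{-4s}\|u\|_{\varrho,0}.
\end{equation}

\noindent{\bf Convention.} Our operators are built from a family of approximate
waves that is admissible of some order $r_0$ (Section \ref{sec:formal}). When we
assert bounds indexed by $r$ or $s$, we mean that any prescribed finite number of
them hold uniformly for small $\e$, provided $r_0$ is large and $I$ is small.

\smallskip
A matrix $T$ is \emph{localized with exponent $m\ge0$} if, for all $s$,
\begin{equation}\label{loc}
\sum_\ell|T_{\ell\ell'}|\,\mathsf w(\ell,\ell')^s\le C_s[\ell']^m,\qquad
\mathsf w(\ell,\ell')=1+\dd(\ell,\ell')[\ell']^{-2/3}.
\end{equation}
One has $[\ell]\le[\ell']\mathsf w(\ell,\ell')$, and therefore
$\mathsf w(\ell,\ell'')\le\mathsf w(\ell,\ell')\mathsf w(\ell',\ell'')$. So
products of localized matrices are localized, and the exponents add. An operator
defined on even or odd functions is viewed as a matrix by composing it with the
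corresponding projection. That projection is localized with exponent $0$.

\subsection{Pseudo-differential operators}

To a symbol $b(\theta,\xi)=\sum b_\ell(\xi)e^{\ii\ell\cdot\theta}$ we associate
the operator $\Op b=b(Ky-\omega t,-\ii\nabla_y)$ on $\T^d_\Gamma$. For
$\xi\in\Gamma^*$ it acts on functions $f(Ky-\omega t)e^{\ii\xi\cdot y}$ by the
matrix $b_{\ell-\ell'}(\xi+k(\ell'))$. We call this space the \emph{fiber} of
$\xi$. Traveling waves form the zero fiber. Products and adjoints have symbols
\begin{equation}\label{sharpp}
(b\#b')_\ell(\xi)=\sum_{\ell'}b_{\ell-\ell'}(\xi+k(\ell'))\,b'_{\ell'}(\xi),\qquad
b^*_\ell(\xi)=\overline{b_{-\ell}(\xi+k(\ell))}.
\end{equation}
For $r\ge2$ define the weights
\[
\varpi_r(0)=\e^{-2},\qquad
\varpi_r(\ell)=\e^{-\min(|\ell|,r)}\jap\ell^r\quad(\ell\ne0).
\]
The exponent of $\e^{-1}$ is subadditive and lies between $1$ and $r$. Hence
\begin{equation}\label{sub}
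\varpi_r(\ell_1+\dots+\ell_n)\le\min(1,\e^{n-r})\prod_i\varpi_r(\ell_i).
\end{equation}
We write $b\in\cS^m$ if the seminorms
\[
|b|_{m,r}=\sum_\ell\varpi_r(\ell)\sup_{\xi\in\R^d,\,|\gamma|\le r}
\jap\xi^{|\gamma|-m}|\pa_\xi^\gamma b_\ell(\xi)|_*
\]
are bounded. Such a symbol is $O(\e)$, and its mean is $O(\e^2)$.

\begin{lemma}{\bf (Calculus).}\label{calc}
If $b\in\cS^m$ and $b'\in\cS^{m'}$, then $b\#b'\in\cS^{m+m'}$,
$b\#b'-bb'\in\cS^{m+m'-1}$ and $b^*-\bar b\in\cS^{m-1}$. One of the two factors
may be an ordinary Fourier multiplier of the same order. If $b\in\cS^0$, then any
convergent power series in $b$ without constant term, for either product, belongs
to $\cS^0$. If $m\ge0$, then $\Op b$ is localized with exponent $m$ on the zero
fiber.
\end{lemma}

\begin{proof}
Apply \eqref{sub}, the mean value theorem and Peetre's inequality to
\eqref{sharpp}. For $n$ factors of order zero, at most $r$ factors are
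differentiated. Peetre's inequality then costs $C\prod\jap{\ell_i}^r$, so
$|b^{\#n}|_{0,r}\le C^n\min(1,\e^{n-r})|b|_{0,2r}^n$. This is summable for small
$\e$. The last claim follows from $\jap{k(\ell')}\le C[\ell']$.
\end{proof}

The multilinear bounds behind the lemma also hold with $\jap\ell^r$ in place of
$\varpi_r(\ell)$. In these \emph{unweighted} seminorms each factor from
$\cS^m$ contributes $O(\e)$.

\section{Expansion of the Dirichlet--Neumann operator}

Let $Z=(X,\eta):\T^d_\Gamma\to\R^d\times\R$ be small, and consider the surface
$(y,0)+Z(y)$. Let $\varphi$ be the harmonic function below it that equals $\psi(y)$
on the surface and satisfies the Neumann condition at the bottom (at $-\infty$ if
$h=\infty$). Let $\cT(Z)\psi$ be the trace of $\nabla_{x,z}\varphi$. With
$\mathbf e$ the vertical unit vector, set
\[
\mathbf t_j=\mathbf e_j+\pa_jZ,\qquad
N\cdot v=\det(\mathbf t_1,\dots,\mathbf t_d,v),\qquad
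J=N\cdot\mathbf e,\qquad\cG=N\cdot\cT(Z).
\]
By Green's formula $\cG$ is symmetric in $L^2(dy)$. It annihilates constants.

\begin{lemma}\label{DN}
One has $\cT(Z)=\sum_{n\ge0}\cT_n[Z,\dots,Z]$, where $\cT_0=(\nabla,\Omega^2)$ and
$\cT_n$ is a multilinear Fourier multiplier $t_n(\xi;j_1,\dots,j_n)$. Here $\xi$
is the frequency of $\psi$, and the $j_i$ are those of $Z$. For $n\ge1$ the
function $t_n$ extends smoothly to $\xi\in\R^d$, with
\[
|\pa_\xi^\gamma t_n|_*\le C_\gamma^n\jap\xi^{1-|\gamma|}
\prod_i\jap{j_i}^{1+|\gamma|}.
\]
\end{lemma}

\begin{proof}
Fix $h_*>0$ with $2h_*<\min I$, and a cutoff $\chi(z)$ that equals $1$ near $0$
and vanishes for $z\le-h_*$. The map $\Sigma(y,z)=(y,z)+\chi(z)Z(y)$ transforms
Laplace's equation into ${\rm div}((1+Q)\nabla\varphi)=0$ on the flat strip. The
matrix $Q$ is a convergent power series in $(\chi\nabla Z,\chi'Z)$ without
constant term. Hence
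\[
\nabla\varphi=\sum_{m\ge0}(-\mathsf PQ)^m\nabla\varphi_0 ,
\]
where $\varphi_0$ is the flat extension of $\psi$ and
$\mathsf P=\nabla\Delta^{-1}{\rm div}$ with homogeneous boundary conditions.

On the mode $\xi\ne0$, with $\kappa=\sqrt{\xi\cdot\xi}$, the kernel of
$\Delta^{-1}$ is
\[
\frac{\sinh(\kappa\max(z,z'))\,\cosh(\kappa(h+\min(z,z')))}{\kappa\cosh\kappa h},
\]
or its limit if $h=\infty$. So $\mathsf Pf$ equals $(f\cdot\mathbf e)\mathbf e$
plus an integral operator with kernel
$O(|\kappa|e^{-{\rm Re}\,\kappa\,|z-z'|})$. For $\xi=0$ only the first term is
present. Thus $\mathsf P$ is bounded on $C([-h_*,0])$, uniformly in
$\xi\in\Gamma^*$. It is also bounded and holomorphic for $\xi$ in a complex conic
neighborhood of $\{|\xi|\ge1/2\}$, and for complex $h$ near $I$ in case (H).

Multiply by $(\Sigma')^{-T}$ at $z=0$ and collect the terms of degree $n$. This
gives $|t_n|\le C^n\jap\xi\prod\jap{j_i}$ on the lattice. Put
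$\mathsf r=2\sum\jap{j_i}$. If $\xi_0$ is real and $|\xi_0|\ge\mathsf r$, the same
bound holds on the complex ball $|\xi-\xi_0|<c|\xi_0|$, because all intermediate
frequencies stay in the cone. Cauchy's estimates prove the claim for
$|\xi|\ge\mathsf r$. For $|\xi|\le2\mathsf r$ we interpolate the lattice values by
translates of a fixed bump function, and we glue the two definitions with a cutoff
at scale $\mathsf r$. The claim holds there because
$1\le(3\mathsf r/\jap\xi)^{|\gamma|}$.
\end{proof}

We apply this to $Z(\theta+Ky)$ and $\psi(\theta+Ky)$, where $Z$ and $\psi$ are now
functions on $\T^\nu$.

\begin{cor}\label{DNcor}
{\rm(i)} The map $(Z,\psi)\mapsto\cT(Z)\psi$ is bounded and analytic from a ball of
$\|\cdot\|_{\varrho,s+1}$ to $\|\cdot\|_{\varrho,s}$, uniformly in $\varrho,\e$ and
smoothly in $h$ in case {\rm(H)}. The matrix entries of its differential are at
most $\jap{\ell'}v_{\ell-\ell'}$, with $\|v\|_{\varrho,s}\le C$.

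{\rm(ii)} If $Z\in\cS^0$ is real, then $\cT(Z)-\cT_0\in\Op\cS^1$ and
$\cG=\Omega^2+\Op(g_1+g_0)$, with $g_1\in\cS^1$ real and $g_0\in\cS^0$.
\end{cor}

\begin{proof}
Sum the series of Lemma \ref{DN}, using \eqref{sub} for (ii). Since $\cG$ is
symmetric, the symbol $g$ of $\cG-\Omega^2$ can be replaced by $(g+g^*)/2$, which
equals ${\rm Re}\,g$ modulo $\cS^0$.
\end{proof}

\section{Non-degeneracy of the frequencies}\label{sec:nd}

\subsection{The twist matrices}\label{sec:twist}

As a function of $|\xi|$, $\Omega$ is increasing and $\Omega/|\xi|$ is strictly
decreasing. Hence
\begin{equation}\label{three}
\Omega(\xi+\xi')<\Omega(\xi)+\Omega(\xi')\qquad(\xi,\xi'\ne0),
\end{equation}
and there are no three-wave resonances. We recall the classical computation of the
nonlinear frequency shift (compare \cite{LP,MF}). The cubic and quartic terms of
the energy are \cite{CS}
\[
H_3=\tfrac12\jap{\eta(|\nabla\psi|^2-(\Omega^2\psi)^2)},\qquad
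H_4=\tfrac12\jap{(\Omega(\eta\,\Omega^2\psi))^2}
+\tfrac12\jap{\eta^2\Delta\psi\,\Omega^2\psi}.
\]
Let $u_a+u_2+\cdots$ be a formal traveling solution with frequency $\wo$. Testing
the third order equation against $\pa_{a_i}u_a$ gives
\begin{equation}\label{cH}
\wo_i-\bo_i=2\bo_i\frac{\pa\cH}{\pa(a_i^2)}+\cdots,\qquad
\cH=H_4(u_a)+\tfrac12dH_3(u_a)[u_2].
\end{equation}
Consider the harmonic $\theta_i\pm\theta_j\ne0$. Put $s_i=k_i/\bo_i$,
$k=k_i\pm k_j$, $\sigma=\bo_i\pm\bo_j$ and
\[
\mathsf f=k\cdot(s_i+s_j)-\sigma\Omega(k)^2,\quad
\mathsf g=s_i\cdot s_j\pm\bo_i\bo_j,\quad
\beta^\pm_{ij}=\frac{(\mathsf f+\sigma\mathsf g)^2}{\sigma^2-\Omega(k)^2}
-\mathsf g^2+\sigma^2\Omega(k)^2 .
\]
At $u_a$, this harmonic of
$(\nabla_\eta H_3,\nabla_\psi H_3,\eta\,\Omega^2\psi)$ equals
$\mathsf c\,(\mathsf g\cos,\mathsf f\sin,\sigma\sin)$. Here $\mathsf c=a_ia_j/2$
if $i\ne j$, and $\mathsf c=a_i^2/4$ if $i=j$. The same harmonic of $u_2$ is
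$\mathsf c\,((\sigma\mathsf y-\mathsf g)\cos,\mathsf y\sin)$, with
$\mathsf y=(\mathsf f+\sigma\mathsf g)/(\sigma^2-\Omega(k)^2)$. It contributes
$\mathsf c^2\beta^\pm_{ij}/4$ to $\cH$. The last term of $H_4$ adds
$-\frac18\sum_{i\ne j}|k_j|^2a_i^2a_j^2-\frac1{16}\sum|k_i|^2a_i^4$. Thus
$\wo=\bo+\widetilde Aa^2+\cdots$, where
\begin{equation}\label{twist}
\begin{gathered}
\widetilde A_{ii}=\frac{\bo_i}{16}(\beta^+_{ii}-4|k_i|^2),\qquad
\widetilde A_{ij}=\frac{\bo_i}8(\beta^+_{ij}+\beta^-_{ij}-2|k_i|^2-2|k_j|^2)
\quad(i\ne j),\\
A_{ij}:=\widetilde A_{ij}-\tfrac12\bo_j\big(1+|k_j|^2\bo_j^{-4}\big)\,k_i\cdot k_j .
\end{gathered}
\end{equation}
The matrix $A$ gives the shift in the frame of the Stokes drift; see Section
\ref{sec:formal}.

\begin{hypo}{\bf (Non-degenerate pair).}\label{hyp}
The sites $S$ satisfy \eqref{sites}, and at the depth $h_0$:
\begin{itemize}
\item[(N1)] $\bo\cdot\ell\ne0$ for all $\ell\ne0$;
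\item[(N2)] $|\bo\cdot\ell|\ne\Omega(k(\ell))$ for all $|\ell|\ge2$;
\item[(N3)] there is $p\ge2$ such that, for all $c\in\R$ and $\xi\in\Gamma^*$, the
equation $|c+\bo\cdot\ell|=\Omega(\xi+k(\ell))$ has at most $p$ solutions $\ell$;
\item[(N4)] $A$ and $\widetilde A$ are invertible.
\end{itemize}
\end{hypo}

\subsection{Verification of the hypothesis}

Let $\cE$ consist of the finite depths of two kinds: those at which (N4) fails for
some $S$ as in \eqref{sites}, and those at which the values of $\Omega$ on the
distinct nonzero lengths occurring in $\Gamma^*$ are linearly dependent over $\Q$.

\begin{lemma}{\bf (Finite depth).}\label{finite}
The set $\cE$ is countable. If $\F$ is algebraic, $\cE$ contains no algebraic
number. If $h_0\in(0,\infty)\setminus\cE$, every $S$ as in \eqref{sites} satisfies
Hypothesis \ref{hyp}.
\end{lemma}

\begin{proof}
The set $\cE$ is the union of the zero sets of countably many analytic functions
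of $h$. We show that none of them vanishes identically. As $h\to\infty$,
\begin{equation}\label{asym}
\pa_h\Omega(\xi)\sim2|\xi|^{3/2}e^{-2h|\xi|}.
\end{equation}
So the constant $1$ and the functions $\Omega(\xi)$ with distinct nonzero lengths
are linearly independent.

For the determinants let $h\to0$. Then
$\Omega(\xi)=\sqrt h\,|\xi|(1-h^2|\xi|^2/6+O(h^4))$. Put $r_i=|k_i|$. If $k_i$ and
$k_j$ do not point in the same direction, then $|\sigma^2-\Omega(k)^2|\ge ch$ and
$\beta^\pm_{ij}=O(h^{-2})$. If they do, then up to factors $1+O(h^2)$,
\[
\mathsf f+\sigma\mathsf g=3h^{-1/2}(r_i\pm r_j),\qquad
\sigma^2-\Omega(k)^2=\pm h^3r_ir_j(r_i\pm r_j)^2 .
\]
In this case $\beta^\pm_{ij}=\pm9/(h^4r_ir_j)+O(h^{-2})$, and the leading terms
cancel off the diagonal. Therefore both $h^{7/2}A$ and $h^{7/2}\widetilde A$
converge to $\diag(9/(16r_i))$.

Now let $\F$ be algebraic. Each of our functions $f$ is algebraic over
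$\overline\Q(e^{h\rho_1},\dots,e^{h\rho_m})$, where the $\rho_i$ form a basis of
the additive group generated by the finitely many lengths involved. The $\rho_i$
are algebraic. Since $f\not\equiv0$, it satisfies a polynomial equation whose
constant term is a nonzero polynomial in the $e^{h\rho_i}$ over $\overline\Q$.
This term vanishes at each zero of $f$. The Lindemann--Weierstrass theorem
\cite{Ba} says that exponentials of $\Q$-linearly independent algebraic numbers
are algebraically independent. So $f$ has no algebraic zero.

Finally let $h_0\notin\cE$. Conditions (N1), (N2), (N4) are immediate. For (N3),
expand in the basis formed by the values of $\Omega$. The number $c+\bo\cdot\ell$
either equals some $\pm\bo_i$, or has no component along any $\bo_i$. Each
alternative determines $\ell$, so $p=2\nu+1$ works.
\end{proof}

\begin{lemma}{\bf (Infinite depth).}\label{deep}
The sets $S$ of Theorem \ref{main}{\rm(iv)} satisfy Hypothesis \ref{hyp} at
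$h_0=\infty$, and they exist in every cone as stated there.
\end{lemma}

\begin{proof}
We use the classical independence of real radicals (compare \cite{Bes}). If $x>0$,
$x^4\in\F$ and $x\notin\F$, then the minimal polynomial of $x$ over $\F$ is
$X^2-x^2$ or $X^4-x^4$. So $x$ has trace zero. Dividing a linear relation by one
of its terms and taking the trace, we see that the distinct lines among the
$\F\,\Omega(\xi)$ form a direct sum.

By assumption the $\bo_i$ lie on distinct lines, which gives (N1). In (N3) the
number $c+\bo\cdot\ell$ lies on a single line. If this is not one of the lines
$\F\bo_i$, then $\ell$ is determined. If it is $\F\bo_i$, then the $\ell_j$ with
$j\ne i$ are determined, and $\ell_i$ solves the quartic equation
$(c+\bo\cdot\ell)^4=|\xi+k(\ell)|^2$. So $p=4\nu+1$ works. For $c=0$ and $\xi=0$
we get $\ell=\ell_ie_i$ with $\ell_i^4=\ell_i^2$, which gives (N2).

The function $\det A\det\widetilde A$ is homogeneous and real analytic on the
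region $0<|k_1|<\dots<|k_\nu|$, which is connected because $d\ge2$. If all $k_i$
point in the same direction, \eqref{twist} reduces to
\[
\widetilde A_{ii}=\tfrac12\bo_ir_i^2,\qquad
\widetilde A_{ij}=\bo_jr_i\min(r_i,r_j)\quad(i\ne j),\qquad
A_{ij}=\widetilde A_{ij}-\bo_jr_ir_j .
\]
Then $A$ is triangular with nonzero diagonal. The matrix
$(r_i^{-2}\widetilde A_{ij}\bo_j^{-1})$ tends to an invertible triangular matrix
as all $r_i/r_{i+1}\to0$. So (N4) holds on a dense open subcone of the region.

Choose lattice vectors $(v_i)$ in the intersection of this subcone with the given
cone. Put $k_i=n_iv_i$, with primes $n_i\in[n,(1+\delta)n]$, where $\delta$ is
small and $n$ is large. The algebraic numbers in the finitely generated field $\F$
form a number field. Hence $\sqrt{n'/n''}\notin\F$ for distinct large primes
$n',n''$. Once $k_1,\dots,k_{i-1}$ are chosen, the conditions
$\sqrt{|k_i|/|k_j|}\notin\F$ therefore exclude at most $i-1$ values of $n_i$.
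\end{proof}

\section{The KAM theorem and the linearized operator}

Sections \ref{sec:red}--\ref{sec:NM} prove the following result.

\begin{thm}{\bf (KAM theorem).}\label{KAM}
Assume Hypothesis \ref{hyp} and let $\delta>0$. There are a neighborhood $I$ of
$h_0$ and $c>0$ such that, for all small $\e$, the amplitude $a=\e\alpha$ persists
for all parameters in a Borel set $\cC\subset\cP$. The error in Definition
\ref{def} is $O(|a|^2)$, and:
\begin{itemize}
\item in case {\rm(A)}, $|\cC|\ge1-\delta$ for each $h\in I$;
\item in case {\rm(H)}, $|\{h\in I:(\alpha,h)\notin\cC\}|\le\e^c$ for each
$\alpha\in[\e^{1/2},1]^\nu$.
\end{itemize}
\end{thm}

\subsection{Lagrangian formulation}\label{sec:lag}

We look for a surface $(y+ct,0)+Z(Ky-\omega t)$ whose points are fluid particles.
Let $D=-\omega\cdot\pa_\theta$, $\nabla=K^T\pa_\theta$ and $U=\cT(Z)\psi$. The
unknown is $w=(Z,\psi,\omega,c,\mathtt b)$. Here $c\in\R^d$, $\mathtt b\in\R$, the
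functions $X,\psi$ are real and odd on $\T^\nu$, and $\eta$ is real and even. We
solve $\cF(w)=0$, where
\[
\cF_1=DZ+(c,0)-U,\qquad
\cF_2=D\psi+\eta+\mathtt b-\tfrac12|U|^2,\qquad
\cF_3=\jap{J\eta}.
\]
By reflection symmetry the vertical component of $\cF_1$ is odd, and all other
components of $\cF$ are even. The conclusions of Corollary \ref{DNcor}(i) hold for
$\cF$ near $\bar w=(0,0,\bo,0,0)$.

The first two equations are the kinematic condition and Bernoulli's law along
trajectories. The Eulerian phase is
\[
Kx-\wo t=\theta+KX(\theta),\qquad\wo=\omega+Kc .
\]
So a small zero of $\cF$ gives a traveling solution of \eqref{ww}, by composing
$(\eta,\psi)$ with the inverse of $\theta\mapsto\theta+KX(\theta)$. Its mean
elevation is conserved and has time average $\cF_3=0$. Gevrey classes are closed
under this inversion and composition.

\subsection{Approximate solutions}\label{sec:formal}

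\begin{lemma}\label{formal}
For every $R$, if $I$ is small, there is a polynomial $w^{(R)}$ in the variables
$a_ie^{\pm\ii\theta_i}$ with $\cF(w^{(R)})=O(|a|^{R+1})$. Its constant term is
$\bar w$. Its linear term is given by $(\eta,\psi)=u_a$ and
$X=-\sum a_i\bo_i^{-2}k_i\sin\theta_i$. For $R\ge3$,
\begin{equation}\label{freq}
\omega=\bo+Aa^2+O(|a|^4),\qquad\wo=\bo+\widetilde Aa^2+O(|a|^4).
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on the degree. The error of degree $n$ is a polynomial in
the same variables. A harmonic with $|\ell|\ge2$ is removed by dividing by
$(\bo\cdot\ell)^2-\Omega(k(\ell))^2$ and by $\bo\cdot\ell$, using (N1) and (N2).
The mean is removed by $c$, $\mathtt b$ and $\jap\eta$.

The coefficients of the harmonic $\theta_i$ are $a_i$ times polynomials in $a^2$.
We add $\psi'\sin\theta_i$ to $\psi$, and a term $\omega'$ of degree $n-1$ to
$\omega_i$. The vertical component of $\cF_1$ and the function $\cF_2$ change by
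$(a_i\omega'-\bo_i^2\psi')\sin\theta_i$ and
$-(a_i\omega'/\bo_i+\bo_i\psi')\cos\theta_i$. This system for
$(a_i\omega',\psi')$ is invertible. Then $X$ is found by dividing by $\bo_i$.

In Eulerian coordinates we obtain a formal solution of \eqref{ww}, so $\wo$ is
given by Section \ref{sec:twist}. To second order, $c$ is the mean of
$(X\cdot\nabla+\eta\pa_z)\nabla\varphi$ for the linear wave. This equals
$\frac12\sum\bo_j(1+|k_j|^2\bo_j^{-4})a_j^2k_j$, and \eqref{freq} follows.
\end{proof}

A family $w(\lambda)$ is \emph{admissible of order $r_0$} if, for some $R\ge r_0$
independent of $\e$, the difference $w-w^{(R)}$ has norm at most $\e^{r_0}$ in
$C^q(\cP;\|\cdot\|_{0,r_0})$. Then $Z,\psi\in\cS^0$. An admissible family need not
solve any equation.

\subsection{The good unknown}

Let $\mathsf H$ be the trace of the Hessian of $\varphi$ on the surface. It is a
symmetric traceless matrix, and $\mathsf H\mathbf t_j=\pa_jU$. These conditions
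determine it analytically from $\nabla Z$ and $\nabla U$. For a variation $\hat w$
write
\[
\hat Z=\sum_j\beta_j\mathbf t_j+\rho\,\mathbf e/J,\qquad
\phi=\hat\psi-U\cdot\hat Z,\qquad\varsigma=\hat\omega+K\hat c .
\]
The function $\phi$ is the trace of the variation of $\varphi$, that is, Alinhac's
good unknown (see \cite{La}). So $\hat U=\mathsf H\hat Z+\cT\phi$. Put
\[
\rho^*=N\cdot\pa_\theta Z,\qquad\phi^*=\pa_\theta\psi-U\cdot\pa_\theta Z,\qquad
\mathfrak a=(1+DU\cdot\mathbf e)/J .
\]
Differentiating $\cF$, and using $\pa_j\psi=U\cdot\mathbf t_j$, gives
\begin{align*}
\hat\cF_1&=(D-\mathsf H)\hat Z-\cT\phi-\varsigma\cdot\pa_\theta Z
+\textstyle\sum_j\hat c_j\mathbf t_j,\\
\hat\cF_2-U\cdot\hat\cF_1&=D\phi+(DU+\mathbf e)\cdot\hat Z
-\varsigma\cdot\phi^*+\hat{\mathtt b},\qquad\qquad\hat\cF_3=\jap\rho .
\end{align*}
We also have
\[
(D-\mathsf H)\mathbf t_j=\pa_j\cF_1,\qquad
(DU+\mathbf e)\cdot\mathbf t_j=\pa_j\cF_2-U\cdot\pa_j\cF_1 .
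\]
Apply $D$ to $\det(\mathbf t_1,\dots,\mathbf t_d,\mathbf e/J)=1$ and use
${\rm tr}\,\mathsf H=0$. This shows that $N\cdot(D-\mathsf H)(\mathbf e/J)$ is
linear in $\nabla\cF_1$ as well.

Let $\cL(w)$ be obtained from $\cF'(w)$ by deleting these three kinds of terms.
Then $\cF'(w)-\cL(w)$ multiplies $\hat Z$ by a function that is linear in
$\nabla\cF(w)$ and analytic in $(\nabla Z,U)$. Write the right-hand side of the
equation $\cL(w)\hat w=f$ in the same frame as $\hat Z$. The equation becomes
\begin{gather}
D\rho-\cG\phi-\varsigma\cdot\rho^*=f_1,\qquad
D\phi+\mathfrak a\rho-\varsigma\cdot\phi^*+\hat{\mathtt b}=f_2,\qquad
\jap\rho=f_3,\label{lin1}\\
D\beta+\hat c+\pi\big(\rho(D-\mathsf H)(\mathbf e/J)-\cT\phi
-\varsigma\cdot\pa_\theta Z\big)=f_0,\label{lin2}
\end{gather}
where $\pi$ takes the coordinates along the $\mathbf t_j$. The functions
$\beta,\phi,f_1$ are odd, and $\rho,f_0,f_2$ are even.

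\begin{prop}{\bf (Localized right inverse).}\label{inverse}
There is $\tau_*$, depending only on $S$ and $h_0$, with the following property.
Given $s$, let $w$ be admissible of sufficiently high order. Then, after shrinking
$I$, there is a Borel set $\cC\subset\{\min\alpha_i\ge\e^{1/2}\}$ with the measure
bounds of Theorem \ref{KAM}. On $\cC$ the vector $\wo$ is Diophantine, and $\cL(w)$
has a real right inverse that satisfies \eqref{loc} with $m=\tau_*$ and $C_s=1$.
\end{prop}

\section{Regularization of the linearized operator}\label{sec:red}

Let $\Pi_0$ be the mean in $y$, and let $\Pi=1-\Pi_0$. In this section operators
act on functions with zero mean in $y$, and $\Op b$ stands for $\Pi(\Op b)\Pi$.
Since $\Pi_0$ has a compactly supported symbol, this changes the calculus only by
terms in $\cS^{-\infty}$. It also lets us modify $\Omega$ near $\xi=0$ to a smooth
positive function. We study
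\[
\cM(\rho,\phi)=(D\rho-\cG\phi,\ D\phi+\Pi(\mathfrak a\rho)),\qquad
\mathsf C(\rho,\phi)=(\rho+\ii\Omega\phi,\ \rho-\ii\Omega\phi).
\]
With $\tau_0$ fixed in Section \ref{sec:blocks}, we use the Diophantine condition
\begin{equation}\label{dio}
|\omega\cdot\ell|\ge\e^3\jap\ell^{-\tau_0}\qquad(\ell\ne0).
\end{equation}
Extend $D^{-1}$ to all of $\cP$ by inserting the factor
$\chi(\e^{-3}\jap\ell^{\tau_0}\omega\cdot\ell)$. Here $\chi$ is smooth, vanishes
near $0$, and equals $1$ outside $(-1,1)$.

This extension preserves $\cS^m$. Indeed, fix $r'\gg r$. For $0<|\ell|<r'$ the
divisors are bounded below by (N1). For $|\ell|\ge r'$ the multiplier has $C^q$
norm at most $(\jap\ell/\e)^C$, while
$\varpi_{r'}/\varpi_r=(\jap\ell/\e)^{r'-r}$.

\begin{lemma}{\bf (Flows of order $1/2$).}\label{flow}
Let $\sF\in\Op\cS^{1/2}$ be symmetric. On the fiber of $\xi$, let $\ell^2_s$ be the
$\ell^2$ space with weight $W^s$, where $W(\ell)=1+|\ell|\jap\xi^{-1/2}$. For
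$|t|\le1$ and $|\gamma|\le q$,
\[
\|\pa_\lambda^\gamma e^{\ii t\sF}\|_{\ell^2_{s+|\gamma|}\to\ell^2_s}
\le C\jap\xi^{|\gamma|/2}.
\]
On the zero fiber $e^{\ii t\sF}$ is localized with exponent $\nu$. On
$\T^d_\Gamma$ it changes $\|\Omega^sv\|_{L^2}$ by a factor $1+O(\e)$, for each
fixed $s\in\R$.
\end{lemma}

\begin{proof}
The entries of $\sF$ and of its $\lambda$-derivatives are at most
$\e\jap\xi^{1/2}W(\ell')$ times a rapidly decreasing function of $\ell-\ell'$.
Moreover
\[
|W(\ell)^s-W(\ell')^s|\le C\jap{\ell-\ell'}^{s}\,W(\ell')^{s-1}\jap\xi^{-1/2}.
\]
By Schur's test $[\sF,W^s]W^{-s}$ is bounded on $\ell^2$, uniformly in $\xi$.
Gronwall's inequality for the Galerkin truncations gives the flow and the bound for
$\gamma=0$. Duhamel's formula gives the derivatives.

The column $\ell'$ in the zero fiber is a translate of the column $0$ in the fiber
of $k(\ell')$. So \eqref{loc} follows from the Cauchy--Schwarz inequality. The last
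claim holds because $[\sF,\Omega^s]\Omega^{-s}\in\Op\cS^0$ has norm $O(\e)$ on
$L^2$.
\end{proof}

\begin{prop}{\bf (Reduction up to a smoothing remainder).}\label{reg}
Given $r$, there are symbols $m_\pm\in\cS^{1/2}$ independent of $\theta$, and a
$2\times2$ symbol $\mathsf R$, all defined on $\cP$, such that
\begin{equation}\label{Rr}
\sum_\ell\sum_{\xi\in\Gamma^*}\varpi_r(\ell)\jap\xi^r|\mathsf R_\ell(\xi)|_*\le C
\end{equation}
and, whenever \eqref{dio} holds,
\[
\Phi_0^{-1}(\ii\cM)\Phi_0=\cD+\Op\mathsf R,\qquad
\cD=\ii D-\diag(\Omega+m_+,-\Omega+m_-).
\]
Here $\Phi_0=\mathsf C^{-1}\Phi_1e^{\ii E\sF}\Phi_2$, with $\sF$ as in Lemma
\ref{flow} and $\Phi_1^{\pm1}-1,\ \Phi_2^{\pm1}-1\in\Op\cS^0$.
\end{prop}

\begin{proof}
\emph{Step 1: symmetrization.} Let
$\Lambda=\Op\sqrt{(\Omega^2+g_1)/\mathfrak a}$ and
$\mathsf m=\sqrt{\mathfrak a(\Omega^2+g_1)}$. Then $\mathsf m$ is real,
$\mathsf m-\Omega\in\cS^{1/2}$, and $\Lambda$ is invertible by Lemma \ref{calc}.
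Both $\cG\Lambda^{-1}$ and $\Lambda\mathfrak a$ equal $\Op\mathsf m$ modulo
$\Op\cS^{-1/2}$. Also $[D,\Lambda]\Lambda^{-1}\in\Op\cS^0$. In the variables
$\rho\pm\ii\Lambda\phi$, the operator $\ii\cM$ therefore becomes
$\ii D-E\Op\mathsf m$ modulo $\Op\cS^0$.

\emph{Step 2: decoupling.} Suppose the off-diagonal part is $b\in\cS^m$ with
$m\le0$. Conjugate by $\exp\Op(Eb/2\mathsf m)$. The commutator with $-E\mathsf m$
cancels $b$, and every other new term has order at most $m-1/2$. After finitely
many steps we obtain an operator $\cA$ whose off-diagonal part is in $\cS^{-n}$,
for any prescribed $n$.

\emph{Step 3: order $1/2$.} Let $\sF$ be the symmetric part of
$\Op D^{-1}(\jap{\mathsf m}-\mathsf m)$, and let $\ad=[\,\cdot\,,\ii E\sF]$.
Taylor's formula gives
\[
e^{-\ii E\sF}\cA e^{\ii E\sF}=\sum_{j<n}\frac{\ad^j\cA}{j!}
+\int_0^1\frac{(1-t)^{n-1}}{(n-1)!}\,
e^{-\ii tE\sF}(\ad^n\cA)e^{\ii tE\sF}\,dt .
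\]
Under \eqref{dio}, the term $\ad(\ii D)$ replaces $\mathsf m$ by $\jap{\mathsf m}$
modulo $\cS^0$. Each application of $\ad$ lowers the order of a diagonal symbol by
$1/2$. It raises the order of an off-diagonal symbol by at most $1/2$. So the sum
equals $\ii D-E\jap{\mathsf m}$, plus a diagonal symbol in $\cS^0$, plus an
off-diagonal symbol in $\cS^{-n/2}$.

The symbol of $\ad^n\cA$ has order $1-n/2$. It contains $n$ factors $\sF$, so its
unweighted seminorms are $O(\e^n)$. Observe that
$\jap{\xi+k(\ell)}^{-1}\le CW(\ell)\jap\xi^{-1/2}$. On the fiber of $\xi$ this
operator therefore maps $\ell^2_{s+n}$ to $\ell^2_s$ with norm
$C\e^n\jap\xi^{1/2-n/4}$. By Lemma \ref{flow}, the symbol of the integral
satisfies
\[
|\mathsf R_\ell(\xi)|_*\le C\e^n\jap\ell^{-s}\jap\xi^{(1+q+s)/2-n/4}.
\]
Taking first $s$ and then $n$ large gives \eqref{Rr} for this term.

\emph{Step 4: lower orders.} Suppose the diagonal part is a Fourier multiplier plus
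$b\in\cS^m$, with $m\le0$. Conjugate by $\exp\Op b'$, where
$\ii Db'=\jap b-b$. This replaces $b$ by $\jap b$ modulo $\cS^{m-1/2}$. It
preserves bounds of the type \eqref{Rr}. Finitely many steps conclude the proof.

All symbols are defined on the whole of $\cP$ through the extension of $D^{-1}$.
The errors in the equations for $\sF$ and $b'$ vanish under \eqref{dio}, and they
are omitted from $\mathsf R$.
\end{proof}

\section{Block reduction and measure estimates}

A \emph{site} is a triple
$x=(\ell_x,\xi_x,\sigma_x)\in\Z^\nu\times(\Gamma^*\setminus\{0\})\times\{\pm\}$. It
belongs to the fiber of $\xi_x-k(\ell_x)$. A \emph{couple} is a pair $(x,y)$ of
sites in the same fiber. We put $\ell_{xy}=\ell_x-\ell_y$, and we call
\[
n_{xy}=1+|\ell_{xy}|+|\xi_x|+|\xi_y|
\]
the \emph{size} of the couple. A $2\times2$ symbol $P$ is identified with the
matrix $P_{xy}=(P_{\ell_{xy}}(\xi_y))_{\sigma_x\sigma_y}$. Couples are always
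counted modulo simultaneous translations of $\ell_x$ and $\ell_y$. The norms
\[
\|P\|_s=\sup_\lambda\sum_{(x,y)}n_{xy}^s\sum_{|\gamma|\le q}
|\pa_\lambda^\gamma P_{xy}|
\]
satisfy $\|PP'\|_s\le C_s(\|P\|_s\|P'\|_0+\|P\|_0\|P'\|_s)$, because
$n_{xz}\le n_{xy}+n_{yz}$. The operator $\cD$ is diagonal, with entries
\[
\mu_x=\omega\cdot\ell_x-\sigma_x\Omega(\xi_x)-m_{\sigma_x}(\xi_x).
\]
Put $\mu_{xy}=\mu_x-\mu_y$. A couple is \emph{exact} if $\mu_{xy}$ vanishes at
$\e=0$, $h=h_0$. By (N3), a set of pairwise exact sites has at most $p$ elements.
By (N2), the sites of the zero fiber with $\mu_x=0$ at $\e=0$, $h=h_0$ are the
$2\nu$ elements of
\[
B_0=\{(\sigma e_i,\sigma k_i,\sigma):\ 1\le i\le\nu,\ \sigma=\pm\}.
\]

\subsection{Elimination of the low harmonics}

\begin{lemma}\label{prelim}
There is $X$ with $\|X\|_r=O(\e)$ such that
\[
(1+X)^{-1}(\cD+\mathsf R)(1+X)=\cD+Y_0+P_0,\qquad
\|Y_0\|_r\le C\e^2,\quad\|P_0\|_r\le\e^{r/2}.
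\]
The matrix $Y_0$ is supported on the diagonal and on a fixed finite set of exact
couples.
\end{lemma}

\begin{proof}
Let $\cO$ be the set of non-exact couples with $|\ell_{xy}|<r$. Fix $\ell_{xy}$ and
let $\xi_y\to\infty$. For equal signs the unperturbed divisor tends to
$\bo\cdot\ell_{xy}$, and its perturbation is $O(\e^2)$. For opposite signs it grows
like $|\xi_y|^{1/2}$, and its perturbation is $O(\e^2|\xi_y|^{1/2})$. By (N1), only
finitely many off-diagonal couples with $|\ell_{xy}|<r$ are exact. Moreover
$|1/\mu_{xy}|_*\le C$ on $\cO$ if $I$ is small.

The identity $(\cD+\mathsf R)(1+X)=(1+X)(\cD+\mathsf R')$ follows from the system
\[
V=\mathsf R+\mathsf RX-X\mathsf R',\qquad
X_{xy}=-1_{\cO}\,V_{xy}/\mu_{xy},\qquad \mathsf R'=1_{\cO^c}V .
\]
We solve it by contraction in the algebra with weight
$\e^{-\min(|\ell_{xy}|,r)/2}n_{xy}^r$. By \eqref{Rr}, $\mathsf R$ has norm
$O(\e^{1/2})$ there. Let $P_0$ be the part of $\mathsf R'$ with $|\ell_{xy}|\ge r$,
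and let $Y_0$ be the rest. The bound on $P_0$ follows from the weight.

In the norm $\|\cdot\|_r$ the system gives $X,\mathsf R'=O(\e)$, and then
$\mathsf R'=1_{\cO^c}\mathsf R+O(\e^2)$. Couples with $|\ell_{xy}|=1$ belong to
$\cO$ by \eqref{three}. The remaining part of $\mathsf R$ is $O(\e^2)$ by
\eqref{Rr}.
\end{proof}

\subsection{Transversality and construction of the blocks}\label{sec:blocks}

Let $\cV$ be the span of $1,\alpha_1^2,\dots,\alpha_\nu^2$ in case (A), and of
$1,\bo_1(h),\dots,\bo_\nu(h)$ in case (H). These functions are linearly
independent, by \eqref{asym}. We norm $\cV$ by the coefficients. Products of at
most $p^2$ unit vectors of $\cV$ form a compact family of nonzero analytic
functions. So there are $q_0\ge1$ and $c>0$ such that, at every point, each of
them has a derivative of order at most $q_0$ with modulus at least $c$. We now fix
\[
q=q_0+1,\qquad\tau_0=q_0(\nu+d+2),\qquad\tau=\tau_0+q_0\nu(\tau_0+2).
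\]
If a complex function $f$ is sufficiently $C^q$-close to this family on a cube,
then on that cube
\begin{equation}\label{sublevel}
|\{|f|\le t\}|\le Ct^{1/q_0}.
\end{equation}
To see this, cover the cube by boundedly many balls on each of which one
directional derivative of ${\rm Re}f$ is bounded below. Then use the standard fact
that $|g^{(j)}|\ge c$ on an interval, with $j\ge1$, implies
$|\{|g|\le t\}|\le C_j(t/c)^{1/j}$ (compare \cite{Ru}).

Let $L$ be a large constant. It is chosen after all the bounds obtained so far,
and it exceeds the sizes of the couples in $B_0$ and of the finite set in Lemma
\ref{prelim}. Constants denoted by $C$ do not depend on $L$. In case (A) we call a
couple \emph{critical} if
\[
n_{xy}>L,\qquad\sigma_x\ne\sigma_y,\qquad|\ell_{xy}|\le n_{xy}^{2/3}.
\]
Then $|\xi_x|,|\xi_y|\ge n_{xy}/3$. In case (H) no couple is called critical.

To treat the first Melnikov conditions at the same time, we add to the zero fiber a
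dummy site $o$, with $\ell_o=0$, $\xi_o=0$ and $\mu_o=0$. Couples $(x,o)$ are not
critical. If their size exceeds $L$, they satisfy $|\ell_x|>n_{xo}^{2/3}$. Put
$\vartheta=1$ in case (A) and $\vartheta=\e^2$ in case (H).

\begin{lemma}{\bf (Transversality).}\label{trans}
Let $\mathsf M=\diag(\mu_{xy})+\mathsf Y$ be a matrix of class $C^q$ on a cube of
parameters. Suppose it is indexed by at most $p^2$ non-critical couples with
$x\ne y$ and $n_{xy}>L$. Suppose the row $(x,y)$ of $\mathsf Y$ has $C^q$ norm at
most $C\e^2/\min(\jap{\xi_x},\jap{\xi_y})$. If $L$ is large, then
\[
\big|\{\|\mathsf M^{-1}\|\ge\e^{-2}t^{-1}\}\big|\le C(\vartheta t)^{1/q_0}.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_{xy}$ and $n=n_{xy}$. We claim that there are a unit vector
$f\in\cV$ and a number $\kappa\ge c\,\e^2\vartheta^{-1}\jap\ell$ such that
\begin{equation}\label{norml}
|\mu_{xy}/\kappa-f|_*\le C(L^{-1/6}+\e).
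\end{equation}
Let $\Delta m=m_{\sigma_x}(\xi_x)-m_{\sigma_y}(\xi_y)$. If $|\ell|>n^{2/3}$, then
$|\Delta m|_*\le C\e^2n^{1/2}\le C\e^2|\ell|n^{-1/6}$. If $|\ell|\le n^{2/3}$ and
the signs agree, the mean value theorem gives
$|\Delta m|_*\le C\e^2|\ell|n^{-1/2}$.

In case (A) these are the only possibilities, and $\ell\ne0$. By \eqref{freq},
\[
\mu_{xy}={\rm const}+\e^2\,\ell\cdot A\alpha^2+O(\e^3|\ell|)-\Delta m .
\]
Take for $\kappa f$ the first two terms, and use (N4).

In case (H) take
$\kappa f=\bo(h)\cdot\ell-\sigma_x|\xi_x|^{1/2}+\sigma_y|\xi_y|^{1/2}$. For
opposite signs $\kappa\ge c(|\xi_x|^{1/2}+|\xi_y|^{1/2})$. Hence $\Delta m$ is
$O(\e^2\kappa)$ in every case, and so is $(\omega-\bo)\cdot\ell$. Finally we use
$|\Omega(\xi)-|\xi|^{1/2}|_*\le C/\jap\xi$ together with
\begin{equation}\label{size}
\jap\ell\min(\jap{\xi_x},\jap{\xi_y})\ge cn .
\end{equation}
This proves \eqref{norml}.

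Divide each row of $\mathsf M$ by its $\kappa$. By \eqref{size} the rows of
$\mathsf Y$ become $O(1/L)$. The new matrix has bounded entries, and its
determinant is $C^q$-close to a product of unit vectors of $\cV$. Cramer's rule and
\eqref{sublevel} conclude the proof.
\end{proof}

The same normalization applies to $\omega\cdot\ell$ and $\wo\cdot\ell$ for every
$\ell\ne0$, with error $O(\e)$. So both $\omega$ and $\wo$ satisfy \eqref{dio}
outside a set of measure $C\e^{1/q_0}$.

We join two distinct sites by a \emph{link} in either of the following cases.
\begin{itemize}
\item The couple is exact, and its size is at most $L$.
\item The couple is critical of size $n$, and $|\mu_{xy}|\le2\e^2n^{-\tau_0}$ at
the center of the dyadic cube that contains $\lambda$ and has side in
$(\frac12n^{-\tau_0-2},n^{-\tau_0-2}]$.
\end{itemize}
Since $|\pa_\alpha\mu_{xy}|\le C\e^2n$, a critical couple satisfies
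\begin{equation}\label{link}
|\mu_{xy}|\le3\e^2n^{-\tau_0}\ \text{ if it is linked},\qquad
|\mu_{xy}|\ge\e^2n^{-\tau_0}\ \text{ if it is not}.
\end{equation}
The \emph{blocks} are the connected components of this graph, except that a
component with more than $p$ sites is broken into single sites. If $x'$ is reached
from $x$ by at most $p$ links, then
\begin{equation}\label{diam}
|\ell_{xx'}|\le C(L+|\xi_x|^{2/3}),\quad
\text{and these links have size at most }C_1(L+|\xi_x|).
\end{equation}
We shrink $I$ so that the finitely many non-exact couples of size at most $2C_1L$
have $|\mu_{xy}|\ge c_L>0$. We require the same of the couples $(x,o)$ of that size
with $x\notin B_0$.

\begin{lemma}{\bf (Size of the blocks).}\label{blocks}
A component that contains a site with $|\xi_x|\le L$ consists of at most $p$
pairwise exact sites. In particular $B_0$ is a block, and $Y_0$ is block diagonal.
Outside a set of parameters of measure $C\vartheta^{1/q_0}/L$, no component is
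broken.
\end{lemma}

\begin{proof}
By \eqref{diam} and \eqref{link}, all links within $p$ steps of such a site are
exact. So (N3) gives the first claim.

In any other component all links are critical. Suppose a site $x$ of such a
component has two neighbors $y\ne y'$. Then $\sigma_y=\sigma_{y'}$. The size
$n_{yy'}$ exceeds $L$ and is comparable to $n_{xy}$ and $n_{xy'}$. By \eqref{link},
$|\mu_{yy'}|\le C\e^2n_{yy'}^{-\tau_0}$. By Lemma \ref{trans}, the parameters for
which some couple $(y,y')$ has this property form a set of measure at most
\[
C\vartheta^{1/q_0}\sum_{n_{yy'}>L}n_{yy'}^{-\nu-d-2}\le C\vartheta^{1/q_0}/L .
\]
For all other parameters these components have at most two sites.
\end{proof}

\subsection{Iterative scheme}

\begin{prop}{\bf (Block reducibility).}\label{reduc}
Let $s_1\ge\tau+1$, and let $r$ be large. Outside a Borel set of measure
$C\vartheta^{1/q_0}/L$ there is $\Psi$ with $\|\Psi^{\pm1}-1\|_{s_1}=O(\e)$ such
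that $\cN=\Psi^{-1}(\cD+\mathsf R)\Psi$ is block diagonal. Moreover, for every
block $B\ne B_0$ of the zero fiber,
\[
\|(\cN|_B)^{-1}\|\le C\e^{-2}\max_{x\in B}\jap{\ell_x}^\tau .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the scheme on all of $\cP$.} Let $M_j=\e^{-(3/2)^j}$ and
$\cN_j=\cD+Y_j$. We start from Lemma \ref{prelim}. For blocks $B\ne B'$ in one
fiber, let $n$ be the largest size of a couple in $B\times B'$. Define the matrix
\[
\sS_j:\ X\mapsto\cN_j|_B\,X-X\,\cN_j|_{B'} ,
\]
of order at most $p^2$. By \eqref{diam}, all sizes in $B\times B'$ are comparable
up to a constant $C_L$.

Multiply $\sS_j^{-1}$ by a smooth cutoff in its Hilbert--Schmidt norm, equal to $1$
up to $\e^{-3}n^\tau$ and to $0$ beyond twice this value. The result
$\sS_{j,\rm ext}^{-1}$ is a smooth function of $\sS_j$ on the space of all
matrices. Its derivatives of order $i$ are $O((\e^{-3}n^\tau)^{i+1})$.

Split $P_j=\Delta_j+P_j'+P_j''$. Here $P_j''$ is the part on pairs of blocks with
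$n>M_j$, and $\Delta_j$ is the block diagonal part of the rest. Define
\[
X_j=-\sS_{j,\rm ext}^{-1}P_j',\qquad Y_{j+1}=Y_j+\Delta_j,\qquad
P_{j+1}=(1+X_j)^{-1}(P_j''+P_jX_j-X_j\Delta_j).
\]
Where the cutoffs equal $1$, the map $1+X_j$ conjugates $\cN_j+P_j$ to
$\cN_{j+1}+P_{j+1}$. Step $j$ involves only links of size at most $C(L+M_j)$. So
the new objects are $C^q$ on each cube of a finite dyadic partition, and their
norms are computed piecewise.

With $\mathtt a=(q+1)(\tau+4)+1$ we have
$\|X_j\|_s\le M_j^{\mathtt a}\|P_j\|_s$. Choose $\mathtt A\ge2\mathtt a+2$ such
that $\mathtt S:=2\mathtt A+2\ge4s_1$, and let $r\ge\mathtt S$. As long as
$M_j^{\mathtt a}\|P_j\|_0$ is small,
\[
\|P_{j+1}\|_0\le C_L\big(M_j^{-\mathtt S}\|P_j\|_{\mathtt S}
+M_j^{\mathtt a}\|P_j\|_0^2\big),\qquad
\|P_{j+1}\|_{\mathtt S}\le C_L\|P_j\|_{\mathtt S}.
\]
By induction $\|P_j\|_0\le M_j^{-\mathtt A}$ and $\|P_j\|_{\mathtt S}\le M_j$.
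Interpolation gives $\|P_j\|_{s_1}\le M_j^{-\mathtt A/2}$. Hence the product of the
maps $1+X_j$ converges to $1+O(\e)$, and
\begin{equation}\label{Yj}
\|Y_j\|_{s_1}\le C\e^2,\qquad
\|Y_{j'}-Y_j\|_0\le2M_j^{-\mathtt A}\quad(j'\ge j).
\end{equation}
The constant $C$ is independent of $L$.

\emph{Step 2: the good parameters.} We now also allow $B'=\{o\}$, when
$B\ne B_0$ lies in the zero fiber. It remains to ensure that
\begin{equation}\label{mel}
\|\sS_j^{-1}\|\le C\e^{-2}n^\tau\qquad\text{whenever }M_j\ge n .
\end{equation}
By \eqref{Yj} it suffices to do so for the first such $j$. We discard the
parameters excluded in Lemma \ref{blocks}. Then no couple in $B\times B'$ is
linked.

Suppose some couple in $B\times B'$ has size at most $L$. Then it has
$|\mu_{xy}|\ge c_L$. Both blocks consist of pairwise exact sites, so the unperturbed
value of $\sS_j$ at $h_0$ is a nonzero multiple of the identity. Only finitely many
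such values occur. Thus \eqref{mel} holds for small $I$ and $\e$.

Otherwise all sizes in $B\times B'$ exceed $L$. By \eqref{diam} they are then
comparable to $n$, with constants independent of $L$. Let $\mathsf M$ be the
principal submatrix of $\sS_j$ on the non-critical couples. By \eqref{Yj}, the
entries of $Y_j$ in the row and in the column of a critical couple are
$O(\e^2n^{-s_1})$. Up to an error of this size, $\sS_j$ is therefore the direct sum
of $\mathsf M$ and a diagonal matrix. By \eqref{link}, the entries of the latter
have modulus at least $\e^2n^{-\tau_0}$. Since $s_1\ge\tau+1$ and $n>L$, the bound
\eqref{mel} follows from
\begin{equation}\label{mel2}
\|\mathsf M^{-1}\|\le\e^{-2}n^\tau .
\end{equation}

Fix a couple of size $n>L$. Either $j=0$ or $M_{j-1}<n$. So $Y_j$ and the two blocks
of the couple depend only on links of size at most $Cn$. Thus $\cP$ splits into at
most $Cn^{\nu(\tau_0+2)}$ cubes on which these blocks are constant and $Y_j$ is
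$C^q$. On each cube where our couple has the largest size in $B\times B'$, we apply
Lemma \ref{trans} with $t=n^{-\tau}$. Its assumption on the rows follows from
\eqref{Yj}. Summing over cubes and couples, \eqref{mel2} fails on a set of measure
at most
\[
C\vartheta^{1/q_0}\sum_{n_{xy}>L}n_{xy}^{\nu(\tau_0+2)-\tau/q_0}
\le C\vartheta^{1/q_0}/L.\qedhere
\]
\end{proof}

\subsection{Inversion of the linearized operator}

\begin{proof}[Proof of Proposition \ref{inverse}]
Let $\cC$ be the set of parameters where Proposition \ref{reduc} applies, where
$\omega$ and $\wo$ satisfy \eqref{dio}, and where $\min\alpha_i\ge\e^{1/2}$. For
large $L$ it has the required measure. On $\cC$ we have
\[
\ii\cM=\Phi\cN\Phi^{-1},\qquad\Phi=\Phi_0\Psi .
\]

The projection $\Pi_0$ of the first equation in \eqref{lin1} gives
$\Pi_0\rho=f_3+D^{-1}\Pi_0(f_1+\varsigma\cdot\rho^*)$. There is no compatibility
condition, because $f_1$ and $\rho^*$ are odd. For $v=\Pi(\rho,\phi)$ we are left
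with
\[
\cM v=\tilde f+\sum_i\varsigma_iW_i,\qquad
W_i=\Pi\big(\rho_i^*,\ \phi_i^*-\mathfrak aD^{-1}\Pi_0\rho_i^*\big),
\]
where $\tilde f=\Pi(f_1,\ f_2-\mathfrak a(f_3+D^{-1}\Pi_0f_1))$. The function
$\Pi_0\rho_i^*$ lies in $\cS^0$ and has no harmonic with $|\ell|=1$. Hence
\[
W_i/a_i=(-\sin\theta_i,\ \bo_i^{-1}\cos\theta_i)+O(\e^{1/2}).
\]

Add to the right-hand side the auxiliary terms $\sum\varsigma_i'W_i'$, with
$W_i'=(\cos\theta_i,\bo_i^{-1}\sin\theta_i)$. Up to $O(\e^{1/2})$, the vectors
$\Phi^{-1}W_i/a_i$ and $\Phi^{-1}W_i'$ equal
$(\ii e^{\ii\theta_i},-\ii e^{-\ii\theta_i})$ and
$(e^{\ii\theta_i},e^{-\ii\theta_i})$. These form a basis of the functions supported
on $B_0$. So we can choose $\varsigma,\varsigma'$ such that $\Phi^{-1}$ of the
right-hand side vanishes on $B_0$. We then invert $\cN$ on the other blocks.

Now take real parts, and project the equation on pairs of parity (odd, even). Both
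$\tilde f$ and $W_i$ have this parity, while $W_i'$ has the opposite one. This
removes the auxiliary terms and leaves $v$ of parity (even, odd). Finally,
$\hat{\mathtt b}$ and $\Pi_0\phi$ are found from the second equation in
\eqref{lin1}, and $\hat c$ and $\beta$ from \eqref{lin2}. In both cases one takes
the mean and then applies $D^{-1}$.

Every operator used here is localized. For $\Psi^{\pm1}$ this holds up to the order
$s_1$, which is at our disposal. For the inverse of $\cN$ it follows from
\eqref{diam}. The only factors with a positive exponent are $\mathsf C$, $\cT$,
$e^{\pm\ii E\sF}$, $D^{-1}$, $1/a_i$ and the inverse of $\cN$. Their exponents are
at most $1$, $1$, $\nu$, $\tau_0+3$, $2$ and $\tau+2$, and each occurs a fixed
number of times. So the total exponent is independent of $s$. Increasing it by one
absorbs the constant, since $[\ell']\ge\e^{-1}$.
\end{proof}

\section{The Nash--Moser iteration}\label{sec:NM}

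Put $s=12(\tau_*+3)+1$. Let $r_0\ge s+\mathfrak s+3$ be an order of admissibility
sufficient for Proposition \ref{inverse}, applied with $s_1\ge\mathfrak s$. Let
$\Pi_N$ be the truncation to $|\ell|\le N$ on the target space of $\cF$.

We say that $w$ is \emph{$N$-regular} if there is a real matrix $T$, respecting the
parities, such that
\begin{equation}\label{band}
T_{\ell\ell'}=0\ \text{ unless }|\ell'|\le N\text{ and }
\dd(\ell,\ell')\le[\ell']^{3/4},\qquad
\sum_\ell|T_{\ell\ell'}|\le[\ell']^{\tau_*},
\end{equation}
and such that $\mathsf E=\cF'(w)T-\Pi_N$ has norm at most $\e$ on
$\|\cdot\|_{0,0}$.

\begin{lemma}{\bf (From $\ell^1$ to Gevrey bounds).}\label{neu}
Let $T$ satisfy \eqref{band}, and let $\|w-\bar w\|_{\varrho,s+1}$ be small. If
$\mathsf E$ has norm at most $2\e$ on $\|\cdot\|_{0,0}$, then it has norm $O(\e)$
on $\|\cdot\|_{\varrho,0}$. Consequently
\[
\cF'(w)\,T(1+\mathsf E)^{-1}=1-(1-\Pi_N)(1+\mathsf E)^{-1}.
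\]
\end{lemma}

\begin{proof}
We must bound
$\sum_\ell e^{\varrho(\mathtt g(\ell)-\mathtt g(\ell'))}|\mathsf E_{\ell\ell'}|$.
Where $\dd(\ell,\ell')\le2[\ell']^{3/4}$, the exponential is bounded by
\eqref{gev}. These terms contribute $O(\e)$.

Elsewhere $\mathsf E_{\ell\ell'}=\sum_{\ell''}\cF'_{\ell\ell''}T_{\ell''\ell'}$, and
only terms with $|\ell-\ell''|\ge[\ell']^{3/4}$ occur. By Corollary \ref{DNcor}(i)
and \eqref{gev}, they contribute at most $C[\ell']^{1+\tau_*-3s/4}\le C\e$.
\end{proof}

\subsection{Proof of Theorem \ref{KAM}}

Choose $R\gg r_0$ and put
\[
w_0=w^{(R)},\quad N_n=\e^{-2}2^{8n},\quad\varrho_n=1+2^{-n},\quad
\e_n=\e^{R(3/2)^n},\quad\delta_n=N_n^{-\tau_*-3}.
\]
Below, exponents $C$ do not depend on $R$, so we may assume
$N_n^C\le\e_n^{-1/2}$ for all $n$. Let $\cC_{-1}=\cP$. Let $\cC_n$ be the set of
$\lambda\in\cC_{n-1}$ for which $w_n(\lambda)$ is $N_n$-regular. We construct $w_n$
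on all of $\cP$ with the following two bounds, both including $q$ derivatives in
$\lambda$:
\begin{align}
\|\cF(w_n)\|_{\varrho_n,0}&\le\e_n
&&\text{on the $\delta_{n-1}$-neighborhood of $\cC_{n-1}$},\label{nm1}\\
\|w_{n+1}-w_n\|_{\varrho_{n+1},r_0}&\le N_n^C\e_n
&&\text{on $\cP$}.\label{nm2}
\end{align}
For $n=0$, \eqref{nm1} follows from Lemma \ref{formal}.

\smallskip
\emph{Inductive step.} By \eqref{nm2} at the earlier steps,
$\|w_n-\bar w\|_{\varrho_n,r_0}=O(\e)$ with $q$ derivatives. Take a maximal
$\delta_n$-separated set $\{\lambda_\iota\}\subset\cC_n$, and let $T_\iota$ be
corresponding matrices. On the ball of radius $3\delta_n$ about $\lambda_\iota$,
the operator $\mathsf E_\iota=\cF'(w_n)T_\iota-\Pi_{N_n}$ has $\ell^1$ norm at most
\[
\e+C\delta_nN_n^{\tau_*+1}\le2\e .
\]
So Lemma \ref{neu} applies on this ball, and so does \eqref{nm1}.

Choose functions $\chi_\iota\ge0$ supported in these balls, with bounded overlap
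and $|\chi_\iota|_*\le C\delta_n^{-q}$, whose sum is $1$ on the
$\delta_n$-neighborhood of $\cC_n$. Define
\[
w_{n+1}=w_n-\sum_\iota\chi_\iota T_\iota(1+\mathsf E_\iota)^{-1}\cF(w_n).
\]
On $\|\cdot\|_{\varrho_n,0}$, the operators $T_\iota$ and
$\pa_\lambda^\gamma\mathsf E_\iota$ have norm at most $N_n^C$. So \eqref{nm2}
follows from \eqref{gev}. Where $\sum\chi_\iota=1$, Taylor's formula gives
\[
\cF(w_{n+1})=(1-\Pi_{N_n})\sum_\iota\chi_\iota(1+\mathsf E_\iota)^{-1}\cF(w_n)
+O(N_n^C\e_n^2).
\]
From $\|\cdot\|_{\varrho_n,0}$ to $\|\cdot\|_{\varrho_{n+1},0}$, the operator
$1-\Pi_{N_n}$ has norm at most $\exp(-2^{n-2}\e^{-1/2})\le\e_n$. This proves
\eqref{nm1} at step $n+1$.

\smallskip
\emph{The good set.} By \eqref{nm2} the limit $w_\infty$ exists on all of $\cP$. It
is admissible of order $r_0$, and $\|w_\infty\|_{1,0}<\infty$. Apply Proposition
\ref{inverse} to $w_\infty$. Let $\lambda\in\cC$, and let $T^\infty$ be the right
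inverse. We show by induction that $\lambda\in\cC_n$ for all $n$.

Let $T$ be the restriction of the matrix $T^\infty$ to the region in \eqref{band}.
Outside the band we have $\mathsf w(\ell,\ell')\ge[\ell']^{1/12}$. The operator
\[
\cL(w_\infty)T-\Pi_{N_n}=\cL(w_\infty)(T-T^\infty\Pi_{N_n})
\]
therefore has column sums at most $C[\ell']^{1+\tau_*-(s-1)/12}\le C\e^2$. Since
$\lambda\in\cC_{n-1}$, the operator $(\cF'(w_n)-\cL(w_\infty))T$ has $\ell^1$ norm
at most
\[
CN_n^{\tau_*+1}\big(\|\cF(w_n)\|_{0,1}+\|w_n-w_\infty\|_{0,3}\big)
\le N_n^C\e_n\le\e^2 .
\]
Thus $w_n(\lambda)$ is $N_n$-regular.

By \eqref{nm1}, $\cF(w_\infty)=0$ on $\cC$. There $|a|\ge\e^{3/2}$, so $w_\infty$
differs from its linear approximation by $O(|a|^2)$. Section \ref{sec:lag} now
gives the required wave. \qed

\smallskip
For reference, the constants were chosen in the following order: $q,\tau_0,\tau$;
then $\tau_*,s,s_1$; then $r,r_0,R$; then $L$; then the final $I$; and last $\e$.

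\subsection{Linear stability and proof of Theorem \ref{main}}

\begin{prop}{\bf (Linear stability).}\label{stab}
Let $h_0\in(0,\infty)\setminus\cE$ and assume \eqref{kite}. Then the waves
constructed in case {\rm(H)} are linearly stable.
\end{prop}

\begin{proof}
In case (H) every block consists of pairwise exact sites. Suppose a block contains
$x$ and $y$ with $\sigma_x=+$ and $\sigma_y=-$. Then
$\bo\cdot\ell_{xy}=\Omega(\xi_x)+\Omega(\xi_y)$ at $h_0$. Since $h_0\notin\cE$,
this forces $\ell_{xy}=e_i+e_j$, $|\xi_x|=|k_i|$ and $|\xi_y|=|k_j|$. By
\eqref{kite}, $\xi_x=k_i$. So the block is a translate of $B_0$, and every other
block has a single sign.

In the variables $\rho=J\hat\eta$ and $\phi=\hat\psi-B\hat\eta$, evaluated along
particles, the linearized system reads
\[
\pa_t\rho=\cG\phi,\qquad\pa_t\phi=-\Pi(\mathfrak a\rho).
\]
It conserves the Hermitian form $Q={\rm Im}\int\bar\rho\phi\,dy$. Write
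$(\rho,\phi)=\Phi(t)v$. The map $\Phi(t)$ is an isomorphism from $H^s\times H^s$ to
$H^s\times\dot H^{s+1/2}$, uniformly in $t$. By Lemma \ref{flow} and the form of
$\Phi$,
\begin{equation}\label{Q}
4Q=\|\Omega^{-1/2}v_-\|_{L^2}^2-\|\Omega^{-1/2}v_+\|_{L^2}^2
+O(\e)\|\Omega^{-1/2}v\|_{L^2}^2 .
\end{equation}
The equation for $v$ couples only modes $(\xi,\sigma)$ that occur in a common
block. On a block of one sign, $Q$ is uniformly definite by \eqref{Q}. So
$|v_B(t)|\le C|v_B(0)|$. The values of $\jap\xi$ in a block are comparable, so this
gives the bound in $H^s$.

It remains to consider the $2\nu$-dimensional space associated with $B_0$. On it
$Q$ is uniformly non-degenerate, by \eqref{Q}. Differentiating $\cF(w)=0$ in
$\theta_i$ shows that $\Pi_0\rho_i^*=0$ and $\cM W_i=0$. Since $\cN$ is invertible
on the other blocks of the zero fiber, the $\nu$ independent solutions $W_i$ lie in
this space. They represent the functions $\pa_{\theta_i}u$.

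The constants $Q(W_i,W_j)$ equal their averages over $\T^\nu$, which vanish by
parity. So the span of the $W_i$ is its own $Q$-orthogonal complement. The
conserved quantities $Q(\,\cdot\,,W_i)$ therefore control the distance from this
span.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Items (i) and (iv) follow from Lemmas \ref{finite} and \ref{deep}, and from Theorem
\ref{KAM} in case (A) with $h=h_0$ and $\delta$ arbitrary.

For (ii), finitely many intervals $I$, attached to depths $h_0\notin\cE$, cover
$[h_1,h_2]$ up to a set of arbitrarily small measure. Apply case (H) with
$\e=\max a_i$ and $\alpha_i=\max(a_i/\e,\e^{1/2})$. Replacing $a$ by $\e\alpha$
changes $u_a$ by $O(|a|^{3/2})$, which Definition \ref{def} allows.

Proposition \ref{stab} gives the first part of (iii). For the second part, let
$b_\e(h)$ be the measure of $\{\alpha:(\alpha,h)\notin\cC\}$. By Fubini's theorem
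$\int_Ib_\e\le C(\e^c+\e^{1/2})$. So $\sum_jb_{2^{-j}}(h)<\infty$ for almost every
$h\in I$, and this implies density one.

For (v), apply case (A) with $h_0=\infty$. For large $n$ the depth $nh$ lies in
$I$. If $(\eta,\psi)$ is a wave at depth $nh$ with sites $S$, then
\[
\big(n^{-1}\eta(\sqrt n\,t,nx),\ n^{-3/2}\psi(\sqrt n\,t,nx)\big)
\]
is a $\Gamma$-periodic wave at depth $h$ with sites $nS$. Densities and the error
$O(|a|^2)$ are preserved by this scaling.
\end{proof}

\appendix
\section{Resonant obstructions}

We prove Theorem \ref{sharp}. Use complex canonical coordinates $z_\xi$,
$\xi\ne0$, in which $H_2=\sum\Omega(\xi)|z_\xi|^2$, and write $\dot f=\{f,H\}$. By
\eqref{three} there is a formal cubic polynomial $\chi$ with $\{\chi,H_2\}=-H_3$.
Let $\res$ keep the monomials that commute with $H_2$. The quartic normal form is
\[
\cH=\res\big(H_4+\tfrac12\{\chi,H_3\}\big).
\]
It is given by \eqref{cH}, with means now taken over $(t,x)$. Harmonics with the
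same $(k,\sigma)$ then produce cross terms.

\begin{lemma}\label{obs}
Suppose $k_*\notin S$. Suppose $\cH$ contains exactly one monomial
$M=P\bar z_{k_*}$ with $P$ a cubic monomial in the modes of $S$, and that its
coefficient is nonzero. Then the conclusion of Theorem \ref{sharp} holds.
\end{lemma}

\begin{proof}
The bracket $\{M,\chi\}$ involves only three-wave divisors in which one wave vector
belongs to a fixed finite set. These are bounded below. So $\{M,\chi\}$ is a
continuous polynomial on $H^{\mathfrak s-2}$. Along a wave with amplitude in
$\e\mathcal K$,
\[
\frac d{dt}\big(M+\{M,\chi\}\big)=Q_6+O(\e^7),\qquad
Q_6=\{M,H_4\}+\{\{M,\chi\},H_3\}.
\]
Bracketing $\{\{M,\chi\},\chi\}$ with $H_2$ shows that $\{\{M,\chi\},H_3\}$ and
$\{\{M,H_3\},\chi\}$ have opposite resonant parts. The Jacobi identity then gives
$\res Q_6=\{M,\cH\}$.

The modes outside $S$ have size $o(\e)$ for all times. So we may set them to zero
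in $Q_6$, with an error $o(\e^6)$. Each of the finitely many remaining non-resonant
monomials is a time derivative up to $O(\e^7)$. The resonant ones add up to a
nonzero multiple of $|P|^2$, and $|P|^2\ge c\e^6$. Averaging over $t\in\R$ gives a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
(a) Take $k_*=k_4=(0,-1)$. Conservation of momentum and frequency leaves only
$P=z_{k_1}z_{k_2}\bar z_{k_3}$. We compute the coefficient of
$a_1a_2a_3a_4\cos(\theta_1+\theta_2-\theta_3-\theta_4)$ in $\cH$, with the formulas
of Section \ref{sec:twist}.

The harmonics $\theta_1+\theta_2$ and $\theta_3+\theta_4$ have $k=0$ and contribute
nothing. Each of the two pairs $(\theta_1-\theta_3,\theta_4-\theta_2)$ and
$(\theta_1-\theta_4,\theta_3-\theta_2)$ has $\sigma=\mathsf f=0$ and
$\mathsf g=-\tanh h$. Each pair contributes $-\mathsf g^2/8$. With
$\zeta=\sum a_je^{\ii\theta_j}$, the resonant part of the last term of $H_4$ is
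that of $-|\zeta|^4/16$. It contributes $-1/2$. The coefficient is therefore
\[
-\tfrac12-\tfrac14\tanh^2h\ne0 .
\]

(b) We use the resonance $k_*=2k_1-k_2$ of Phillips \cite{Ph}. If $k_1$ and $k_2$
are linearly independent, momentum leaves only $P=z_{k_1}^2\bar z_{k_2}$.

First let $h=\infty$, $k_1=(1,0)$ and $k_2=k_1+t(1,m)$. The detuning
$2\Omega(k_1)-\Omega(k_2)-\Omega(k_*)$ equals $t^2(\frac14-\frac12m^2)+O(t^4)$. For
small $t>0$ it has a simple zero $m$ near $1/\sqrt2$. The difference harmonics have
$\mathsf f,\mathsf g,\sigma=O(t)$ and $\Omega(k)^2\ge t$, so they contribute $O(t)$
to $\cH$. As $t\to0$, the remaining terms tend to the resonant part of
$|\zeta|^4/8$. So the coefficient of
$a_1^2a_2a_*\cos(2\theta_1-\theta_2-\theta_*)$ tends to $1/2$.

Fix a small $t$. The simple zero persists for large finite $h$, with a nonzero
coefficient. There the $h$-derivative of the detuning is nonzero, by \eqref{asym},
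because $|k_*|<|k_1|<|k_2|$. By the implicit function theorem and scaling, there is
an open cone of pairs $(k_1,k_2)\in(\R^d)^2$ for which Lemma \ref{obs} applies at
some finite depth. This cone contains a pair $S$ of vectors of $\Gamma^*$. If $S$
is obstructed at depth $h$, then $nS$ is obstructed at depth $h/n$ for every
integer $n\ge1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A. Baker, \emph{Transcendental Number Theory}, Cambridge University
Press, 1975.

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, \emph{Time quasi-periodic
gravity water waves in finite depth}, Invent. Math. 214 (2018), 739--911.

\bibitem{BBM} T. Barbieri, M. Berti, M. Mazzucchelli, \emph{Equivariant critical
point theory and bifurcation of 3d gravity-capillary Stokes waves},
arXiv:2603.27847.

\bibitem{Be} M. Berti, \emph{Long time dynamics of space periodic water waves},
arXiv:2512.22115.

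\bibitem{BB} M. Berti, P. Bolle, \emph{Cantor families of periodic solutions for
completely resonant nonlinear wave equations}, Duke Math. J. 134 (2006), 359--419.

\bibitem{BFM1} M. Berti, L. Franzoi, A. Maspero, \emph{Traveling quasi-periodic
water waves with constant vorticity}, Arch. Ration. Mech. Anal. 240 (2021),
99--202.

\bibitem{BFM2} M. Berti, L. Franzoi, A. Maspero, \emph{Pure gravity traveling
quasi-periodic water waves with constant vorticity}, Comm. Pure Appl. Math. 77
(2024), 990--1064.

\bibitem{BM} M. Berti, R. Montalto, \emph{Quasi-periodic standing wave solutions of
gravity-capillary water waves}, Mem. Amer. Math. Soc. 263 (2020), no. 1273.

\bibitem{Bes} A. S. Besicovitch, \emph{On the linear independence of fractional
powers of integers}, J. London Math. Soc. 15 (1940), 3--6.

\bibitem{Bo1} J. Bourgain, \emph{On Melnikov's persistency problem}, Math. Res.
Lett. 4 (1997), 445--458.

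\bibitem{Bo2} J. Bourgain, \emph{Quasi-periodic solutions of Hamiltonian
perturbations of 2D linear Schr\"odinger equations}, Ann. of Math. 148 (1998),
363--439.

\bibitem{CN} W. Craig, D. Nicholls, \emph{Traveling two and three dimensional
capillary gravity water waves}, SIAM J. Math. Anal. 32 (2000), 323--359.

\bibitem{CS} W. Craig, C. Sulem, \emph{Numerical simulation of gravity waves},
J. Comput. Phys. 108 (1993), 73--83.

\bibitem{CW} W. Craig, C. E. Wayne, \emph{Newton's method and periodic solutions of
nonlinear wave equations}, Comm. Pure Appl. Math. 46 (1993), 1409--1498.

\bibitem{EK} L. H. Eliasson, S. Kuksin, \emph{KAM for the nonlinear Schr\"odinger
equation}, Ann. of Math. 172 (2010), 371--435.

\bibitem{FG} R. Feola, F. Giuliani, \emph{Quasi-periodic traveling waves on an
infinitely deep perfect fluid under gravity}, Mem. Amer. Math. Soc. 295 (2024),
no. 1471.

\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, \emph{Quasi-resonant normal form
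and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.

\bibitem{FMT} R. Feola, R. Montalto, S. Terracina, \emph{Time quasi-periodic
three-dimensional traveling gravity water waves}, arXiv:2509.10318.

\bibitem{GZ} J. Geng, G. Zhou, \emph{Quasi-periodic traveling waves for the
quasi-geostrophic equation on the $\beta$-plane}, arXiv:2612.16460.

\bibitem{IP1} G. Iooss, P. Plotnikov, \emph{Small divisor problem in the theory of
three-dimensional water gravity waves}, Mem. Amer. Math. Soc. 200 (2009), no. 940.

\bibitem{IP2} G. Iooss, P. Plotnikov, \emph{Asymmetrical three-dimensional
travelling gravity waves}, Arch. Ration. Mech. Anal. 200 (2011), 789--880.

\bibitem{IPT} G. Iooss, P. Plotnikov, J. Toland, \emph{Standing waves on an
infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177 (2005),
367--478.

\bibitem{La} D. Lannes, \emph{Well-posedness of the water-waves equations},
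J. Amer. Math. Soc. 18 (2005), 605--654.

\bibitem{LP} M. S. Longuet-Higgins, O. M. Phillips, \emph{Phase velocity effects in
tertiary wave interactions}, J. Fluid Mech. 12 (1962), 333--336.

\bibitem{MF} P. A. Madsen, D. R. Fuhrman, \emph{Third-order theory for bichromatic
bi-directional water waves}, J. Fluid Mech. 557 (2006), 369--397.

\bibitem{Ph} O. M. Phillips, \emph{On the dynamics of unsteady gravity waves of
finite amplitude. Part 1}, J. Fluid Mech. 9 (1960), 193--217.

\bibitem{PP} C. Procesi, M. Procesi, \emph{A KAM algorithm for the resonant
non-linear Schr\"odinger equation}, Adv. Math. 272 (2015), 399--470.

\bibitem{Ru} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly
integrable Hamiltonian systems}, Regul. Chaotic Dyn. 6 (2001), 119--204.

\bibitem{YY} Z. You, X. Yuan, \emph{Quasi-periodic dynamics for multi-dimensional
quasi-linear Schr\"odinger equations via resonant mode control}, arXiv:2601.13611.

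\bibitem{Z} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude
on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968), 190--194.

\end{thebibliography}

\end{document}
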